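\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Hyp}{{\mathbb H}}
\newcommand{\sinf}{S^{2}(\infty)}
\newcommand{\A}{{\mathcal A}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Sol}{{\mathcal S}}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\II}{\mathrm{II}}

\title[Families of area-minimizing disks in hyperbolic space]{Infinite-dimensional families of area-minimizing disks in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the set of all area-minimizing surfaces in $\Hyp^3$ having a given Jordan curve as boundary at infinity. We find an open set of quasicircles, containing limit sets of quasi-Fuchsian groups of every genus, for which this set is a path connected compact space of infinite dimension. Its elements are disks, and each of them is a leaf of a minimal foliation of the region between two extremal solutions. These two solutions behave like the pure phases of a phase transition model, and they can be prescribed along arbitrary disjoint open subsets of the curve. The proof combines a bifurcation from a degenerate closed minimal surface with barriers given by the spectral gap of the hyperbolic plane.
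\end{abstract}
\maketitle

{\small \tableofcontents}

\section{Introduction}
Let $(\Hyp^3,g)$ be the hyperbolic space, viewed as the unit ball with boundary $\sinf$. Let $\Lambda\subset\sinf$ be a Jordan curve with complementary domains $\Om^-$ and $\Om^+$, and denote by $P(E;B)$ the hyperbolic perimeter of a set $E$ in an open set $B$. We are interested in the solutions of the asymptotic Plateau problem for $\Lambda$, in the following sense.

\begin{definition}\label{def}
A set $E\subset\Hyp^3$ of locally finite perimeter is a local minimizer if $P(E;B)\le P(F;B)$ whenever $B$ is a ball and $E\triangle F\Subset B$. We denote by $\A(\Lambda)$ the space, with the $L^1_{loc}$ topology, of the local minimizers that contain all points of $\Hyp^3$ near each point of $\Om^-$ and no point near each point of $\Om^+$.
\end{definition}

The boundaries of these sets are the area-minimizing surfaces asymptotic to $\Lambda$. Their existence is due to Anderson \cite{A1} and, for irregular data, to Lang \cite{La}. Pisante and Ponsiglione \cite{PP} obtained them as subsequential limits of minimizers of the Allen--Cahn energy with boundary values $\pm1$ on $\Om^\pm$. It is natural to ask to what extent the data at infinity determine the interface, that is, how large $\A(\Lambda)$ can be.

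The known results suggest that it is small. It is a point for a generic curve in the uniform topology \cite{C}, and for a quasicircle spanning a minimal disk with principal curvatures in $[-1,1]$ (see \cite{U,HLS}). A generic $C^{3,\alpha}$ curve spans finitely many minimal surfaces of each genus \cite{AM}. Limit sets of quasi-Fuchsian groups may span several invariant minimal disks \cite{A2,HW}, but a quasi-Fuchsian manifold has only finitely many least area fibers and no one-parameter family of closed minimal surfaces \cite{A2}. Huang, Lowe and Seppi \cite{HLS} constructed a quasicircle, which is not a limit set, spanning uncountably many stable disks by means of infinitely many binary choices. They point to Anderson's finiteness theorem as a possible obstacle to finding infinitely many disks for a limit set. They also record the folklore conjecture that no Jordan curve spans a one-parameter family of minimal surfaces.

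In this paper we show that $\A(\Lambda)$ can be infinite-dimensional, and that this happens on an open set of quasicircles. Our building block is a solution which is unique but degenerate. Throughout, quasi-Fuchsian groups are isomorphic to the fundamental group of a closed oriented surface.

\begin{theorem}\label{degthm}
For every $\mathfrak g\ge2$ there is a quasi-Fuchsian group $\Gamma_*$ of genus $\mathfrak g$, with limit set $\Lambda_*$, such that $\A(\Lambda_*)$ consists of a single set $E_*$. Its boundary $\Sigma_*$ is a disk, and the closed surface $\Sigma_*/\Gamma_*$ carries a positive Jacobi field.
\end{theorem}

Degenerate stable surfaces occur at the turning points of Uhlenbeck's branches \cite{U}, where the holonomy is not known to be discrete in general. They also occur in quasi-Fuchsian manifolds as outermost surfaces that do not minimize area \cite{GLP}. Examples of uniqueness with principal curvatures larger than one are given in \cite{HL}. For our purposes it is essential to have degeneracy and uniqueness together. Perturbing $\Gamma_*$ we obtain our main result.

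\begin{theorem}\label{mainthm}
For every $\mathfrak g\ge2$ there are a quasi-Fuchsian group $\Gamma_0$ of genus $\mathfrak g$, with limit set $\Lambda_0$, and a number $K>1$ with the following property. If $\omega$ is any $K$-quasiconformal homeomorphism of $\sinf$ and $\Lambda=\omega(\Lambda_0)$, then:
\begin{itemize}
\item[i)] The boundary of every $E\in\A(\Lambda)$ is a properly embedded disk. The boundaries $\Sigma^-$ and $\Sigma^+$ of the smallest and of the largest element of $\A(\Lambda)$ are at positive distance from each other.
\item[ii)] For every $E\in\A(\Lambda)$, the disk $\partial E$ is a leaf of a continuous foliation $\{\Sigma_t\}_{t\in[0,1]}$ of the closed region between $\Sigma^-$ and $\Sigma^+$ by area-minimizing disks asymptotic to $\Lambda$.
\item[iii)] The space $\A(\Lambda)$ is compact, path connected and of infinite covering dimension.
\end{itemize}
In particular, these conclusions hold for the limit sets of all groups in a non-empty open subset of the quasi-Fuchsian space of genus $\mathfrak g$.
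\end{theorem}

Thus uniqueness is not generic in the quasiconformal topology, and the conjecture recalled above fails on an open set of quasicircles, even for area-minimizing disks. By iii), the solutions cannot be accounted for by symmetries of the curve. There is no conflict with \cite{A2}, because our families do not consist of invariant surfaces.

The missing boundary condition is a second datum, carried by the curve itself. The next result has the form of the existence theorem \cite[Theorem 1.2]{PP} for phase transitions, with $\Lambda$ in place of the sphere at infinity and $\Sigma^\pm$ in place of the two wells.

\begin{theorem}\label{phasethm}
Let $\Lambda$ be as in Theorem \ref{mainthm} and let $I^+$, $I^-$ be disjoint relatively open subsets of $\Lambda$. Then there is $E\in\A(\Lambda)$ such that $\operatorname{dist}(p,\Sigma^\pm)\to0$ whenever $p\in\partial E$ tends to a point of $I^\pm$.
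\end{theorem}

Let us describe the mechanism. The Jacobi operator of $\Sigma_*/\Gamma_*$ has a kernel, but on the universal cover it has a spectral gap, as in Brooks' theorem on non-amenable coverings \cite{Br}. A small deformation of the group makes the closed surface unstable, while the gap persists. The equation for nearby minimal graphs then resembles an Allen--Cahn equation on $\Hyp^2$ with a weak double well. For that equation, Birindelli and Mazzeo \cite[Theorem 1.3]{BM} found infinite-dimensional families of solutions near the unstable state, and their result is the model for ours. Prescribing the phases by barriers attached to half-planes and by exhaustion is an idea we take from \cite{PP}. The group $\Gamma_*$ is obtained by following a branch of \cite{U} on a surface with a short geodesic, so that near this geodesic the minimal surface approaches the helicoid of critical pitch. The stability threshold for helicoids was found in \cite{W}, and their invariant competitors were studied in \cite{Pa}. We prove what we need about them in Section \ref{onedim}.

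We leave several questions open. We do not address Anderson's conjecture on families of \emph{closed} minimal surfaces in general hyperbolic three-manifolds, nor the case of higher dimensions. It would be interesting to know whether $\A(\Lambda)$ is a Hilbert cube, and whether the Allen--Cahn minimizers of \cite{PP} form similar families for a fixed small length scale.

\section{Preliminary overview on minimal surfaces in hyperbolic space}
We collect here the comparison principles, the equations and the facts on quasiconformal maps that will be used later.

\subsection{Local minimizers of the perimeter}
We represent a local minimizer by an open set whose boundary is the support of its perimeter measure. This boundary is an analytic, properly embedded minimal surface without compact components. Every sequence of local minimizers has a subsequence converging in $L^1_{loc}$ to a local minimizer, and the boundaries converge smoothly, with multiplicity one, on compact sets (see \cite{Si}).

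We call $D$ \emph{inner minimizing} if the inequality in Definition \ref{def} holds for competitors $F\subset D$, and \emph{outer minimizing} if it holds for $F\supset D$. A set with both properties is a local minimizer, because
\begin{equation}\label{submod}
P(E\cap F;B)+P(E\cup F;B)\le P(E;B)+P(F;B).
\end{equation}

\begin{lemma}\label{comp}
Let $E$ be a local minimizer. If $F\setminus E\Subset B$, then $P(F\cap E;B)\le P(F;B)$. If $D$ is inner minimizing and $D\setminus E$ is bounded, then $D\subset E$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{submod} and $P(E;B)\le P(E\cup F;B)$. For the second one, \eqref{submod} and $P(D;B)\le P(D\cap E;B)$ give $P(D\cup E;B)\le P(E;B)$ for large $B$. Hence $D\cup E$ is a local minimizer which agrees with $E$ outside a compact set. Every component of either boundary is unbounded, so the two sets coincide by analytic continuation.
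\end{proof}

The space $\A(\Lambda)$ is not empty (see \cite{La} or \cite[Theorem 1.5]{PP}). Half-spaces are local minimizers. By Lemma \ref{comp}, every $E\in\A(\Lambda)$ therefore contains the half-space over any closed round disk in $\Om^-$ and misses the half-space over any such disk in $\Om^+$. In particular $\partial E$ lies in the convex hull of $\Lambda$. It also follows that, if $\Lambda_k\to\Lambda$ uniformly as parametrized curves, with compatible choices of $\Om^\pm$, then limits of elements of $\A(\Lambda_k)$ belong to $\A(\Lambda)$. The next lemma is well known (compare \cite{C}).

\begin{lemma}\label{extr}
The space $\A(\Lambda)$ has a smallest element $E^-$ and a largest element $E^+$, which are invariant under all isometries preserving $\Om^-$. The set $E^+$ is the decreasing limit of sets $E_j\in\A(\Lambda_j)$ with $\overline{\Om^-}\subset\Om^-_j$, and a symmetric statement holds for $E^-$.
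\end{lemma}
\begin{proof}
Let $\Lambda_j$ be the images of concentric circles of radii increasing to $1$ under a Riemann map onto $\Om^+$. Let $\Om_j^-$ be the side of $\Lambda_j$ containing $\Lambda$, and choose $E_j\in\A(\Lambda_j)$. If $E\in\A(\Lambda)$ or $E=E_{j+1}$, then $E\setminus E_j$ is bounded, so $E\subset E_j$. The limit of the $E_j$ contains every element of $\A(\Lambda)$ and misses the half-spaces over disks in $\Om^+$. It is thus the largest element, and invariance follows. For $E^-$ we pass to complements.
\end{proof}

\subsection{Minimal immersions and normal graphs}
Near a two-sided minimal surface with unit normal $\nu$ we use the coordinates $(x,z)\mapsto\exp_x(z\nu)$. We denote by $\M(v)$ the mean curvature of the graph $\{z=v(x)\}$, defined as minus the divergence of its upward unit normal. The linearization of $\M$ at zero is the Jacobi operator $L=\Delta+2\lambda^2-2$, where $\pm\lambda$ are the principal curvatures.

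Let $(X,g_0)$ be a closed oriented hyperbolic surface and $q$ a holomorphic quadratic differential on it. The tensors
\begin{equation}\label{data}
\mathrm I=e^{2u}g_0,\qquad \II=t\operatorname{Im}q
\end{equation}
are the fundamental forms of an equivariant minimal immersion $\Hyp^2\to\Hyp^3$ exactly when the Gauss equation holds \cite{U}:
\begin{equation}\label{gauss}
\Delta_0u+1-e^{2u}-t^2|q|^2e^{-2u}=0 .
\end{equation}
Here $\Delta_0$ and $|q|$ refer to $g_0$. We have $\lambda=t|q|e^{-2u}$, and the linearization of \eqref{gauss} in $u$ is $e^{2u}L$. If the largest eigenvalue of $L$ on $X$ is not positive, the immersion is stable, and $\lambda$ is bounded by a universal constant \cite{Sc}.

Distances and balls in $\Hyp^2$ always refer to $g_0$. We write $\|v\|$ for the supremum of the $C^{2,1/2}$ norms of $v$ on unit balls, normalized so that it dominates $|v|+|\nabla v|+|\nabla^2v|$. Functions on $X$ are measured through their lifts.

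\subsection{Almost isometries}\label{almost}
We say that an orientation preserving diffeomorphism $\Phi$ of $\Hyp^3$ is \emph{$\eta$-admissible} if $\Phi^*g-g$ and its first three covariant derivatives are bounded by $\eta<1/2$. Such a map is bi-Lipschitz, so it extends to a homeomorphism of the closed ball. If $\Phi_i$ is $\eta_i$-admissible and $\eta_i\to0$, then, after composition with isometries on the left, $\Phi_i\to\mathrm{id}$ in $C^3_{loc}$. By the Morse lemma the convergence is also uniform on the closed ball.

The barycentric extension $\Phi_\omega$ of a homeomorphism $\omega$ of $\sinf$ is smooth in $\Hyp^3$ and natural with respect to M\"obius maps. It depends continuously on $\omega$ in $C^\infty_{loc}$, and it is the identity for $\omega=\mathrm{id}$ (see \cite{DE}). Normalized $K$-quasiconformal maps tend to the identity as $K\to1$. Hence, for every $\eta$ there is $K>1$ such that $\Phi_\omega$ is $\eta$-admissible whenever $\omega$ is $K$-quasiconformal.

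We also use quasiconformal stability \cite{Ma}. Representations converging to a quasi-Fuchsian one are eventually quasi-Fuchsian, and they are conjugate to the limit by quasiconformal maps that tend to the identity and have dilatation tending to $1$.

\section{One-dimensional minimal surfaces}\label{onedim}
In this section we study minimal surfaces invariant under screw motions. They will describe the geometry of $\Sigma_*$ near a short geodesic.

\subsection{One-dimensional reduction}
In Fermi coordinates around a geodesic we have $g=dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dz^2$. Fix $a>0$. We call \emph{invariant} any object preserved by the screw motions $(r,\theta,z)\mapsto(r,\theta+as,z+s)$, and we set
$$
V(r)=(\cosh^2r+a^2\sinh^2r)^{1/2},\qquad \rho(r)=\sinh r\cosh r .
$$
The helicoid $H_a$ is parametrized by $(r,s)\mapsto(r,as,s)$, where $r$ is allowed to be negative. With $dy=dr/V$, its fundamental forms are
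\begin{equation}\label{helforms}
\mathrm I=V^2(ds^2+dy^2),\qquad \II=2a\,ds\,dy ,
\end{equation}
and on invariant functions $Lv=V^{-1}(Vv')'+2(a^2V^{-4}-1)v$. The helicoid is the image of a totally geodesic plane under $(r,\theta,z)\mapsto(r,\theta+az,z)$, which is a bi-Lipschitz map of $\Hyp^3$. It is therefore bi-Lipschitz embedded and asymptotic to a Jordan curve $\Lambda_a$.

The space of orbits is a plane with polar coordinates $r$ and $\phi=\theta-az$. The area of an invariant surface between $z=0$ and $z=1$ is the length of its profile in the smooth complete metric
$$
\hat g=V^2dr^2+\rho^2d\phi^2 .
$$
So invariant minimal surfaces correspond to geodesics of $\hat g$, and $H_a$ corresponds to the diameter with ends at $\phi=0$ and $\phi=\pi$. By Clairaut's relation, on a geodesic that misses the origin $\rho$ has a single minimum $c>0$. On each of its two branches $r\to\infty$ and
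\begin{equation}\label{clairaut}
\Big|\frac{d\phi}{dr}\Big|=\frac{cV}{\rho\sqrt{\rho^2-c^2}} .
\end{equation}
Let $\Theta(c)>0$ be the total variation of $\phi$ along it. We write $V/\rho'=h(\rho^2)$, where
$$
h(\xi)=\sqrt{\frac{1+a^2}2}\,\frac{\sqrt{p-p_0}}{p},\qquad p=\sqrt{1+4\xi},\qquad p_0=\frac{a^2-1}{a^2+1}.
$$
Note that $h(0)=1$. The substitution $\rho^2=c^2+x^2$ gives
\begin{equation}\label{theta}
\Theta(c)=\pi+2c\int_0^\infty\frac{h(c^2+x^2)-1}{c^2+x^2}\,dx ,
\end{equation}
which is smooth up to $c=0$.

\begin{lemma}\label{angle}
If $a>1$, then $\pi-\Theta(c)=c\,(c^2+\frac14)^{-1/2}J(c^2)$, where $J$ is smooth on $[0,\infty)$ and $J'>0$.
\end{lemma}
\begin{proof}
Here $p_0\in(0,1)$. The function $h$ is holomorphic on $\C\setminus(-\infty,-\sigma_0]$, where $\sigma_0=(1-p_0^2)/4$. It is $O(|\xi|^{-1/4})$ at infinity and $O(|\xi+\frac14|^{-1/2})$ near $-\frac14$. By Cauchy's formula,
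$$
h(\xi)=\int_{\sigma_0}^\infty\frac{\mu(\sigma)}{\xi+\sigma}\,d\sigma,\qquad \mu(\sigma)=-\frac1\pi\operatorname{Im}h(-\sigma+i0).
$$
For $\sigma_0<\sigma<\frac14$ we have $0<p<p_0$, and $h(-\sigma+i0)$ is a positive multiple of $i$. For $\sigma>\frac14$ the number $p$ is a positive multiple of $i$, and the argument of $h(-\sigma+i0)$ lies in $(-\pi/4,0)$. Thus $\mu(\sigma)$ has the sign of $\sigma-\frac14$.

We insert $(h(\xi)-1)/\xi=-\int\mu(\sigma)\sigma^{-1}(\xi+\sigma)^{-1}d\sigma$ in \eqref{theta} and integrate in $x$. This gives the stated formula with
$$
J(\xi)=\pi\int_{\sigma_0}^\infty\frac{\mu(\sigma)}{\sigma}\Big(\frac{\xi+1/4}{\xi+\sigma}\Big)^{1/2}d\sigma .
$$
The $\xi$-derivative of the last factor also has the sign of $\sigma-\frac14$, so $J'>0$.
\end{proof}

\subsection{A uniqueness property for the critical helicoid}
We say that $H_a$ is \emph{critical} if it has a bounded positive invariant Jacobi field.

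\begin{proposition}\label{crit}
Let $H_a$ be critical. Then the following holds.
\begin{itemize}
\item[i)] There is a positive invariant Jacobi field $j$ with $|j|+|j'|=O(e^{-2|r|})$.
\item[ii)] The space $\A(\Lambda_a)$ has only one element, whose boundary is $H_a$.
\item[iii)] Let $\chi(r)$ have compact support. There is no family of invariant functions $v_\tau$, with $\tau\searrow0$, that satisfies $v_\tau(0)=\tau$, has $C^2$ norm $O(\tau)$, and solves $\M(v_\tau)=F(\tau)\chi$ with $F(\tau)=o(\tau^3)$.
\end{itemize}
\end{proposition}
\begin{proof}
Consider the geodesics meeting the ray $\phi=\pi/2$ orthogonally at $\rho=c$. Differentiating at $c=0$ we obtain an even invariant Jacobi field $j$ with $j(0)=1$. The normal component of $\partial_\theta$ along $H_a$ is $\rho/V$, so \eqref{clairaut} gives
$$
j(r)=\frac{\rho}{V}\Big(-\frac{\Theta'(0)}2+\int_r^\infty\frac{V}{\rho^2}\Big)\qquad\text{for }r>0 .
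$$
The even part of a bounded positive invariant Jacobi field is a positive multiple of $j$. Since $\rho/V$ is unbounded, $\Theta'(0)=0$, and i) follows.

If $a\le1$, then $j$ would be subharmonic with an interior maximum, which is impossible. So Lemma \ref{angle} applies, with $J(0)=0$, and we get
\begin{equation}\label{cubic}
0<\Theta(c)<\pi\ \text{ for all }c>0,\qquad \Theta(c)=\pi-\kappa c^3+O(c^5)\ \text{ with }\kappa>0 .
\end{equation}

The extremal elements of $\A(\Lambda_a)$ are invariant. Their boundaries therefore correspond to unions of complete geodesics whose ends have limit angles in $\pi\Z$. By \eqref{cubic} the only such geodesic is the diameter corresponding to $H_a$. This proves ii).

Suppose that a family as in iii) exists. The profile $\beta$ of the graph of $v_\tau$ has ends at $\phi=0$ and $\phi=\pi$, because $v_\tau$ is bounded. Its geodesic curvature is $o(\tau^3)$ and vanishes outside a fixed compact set. Let $\gamma$ be the geodesic that coincides with $\beta$ along the end $\phi=\pi$. By Gronwall's lemma, $\gamma$ and $\beta$ are $o(\tau^3)$-close in $C^1$ on compact sets. By \eqref{clairaut}, the limit angle of an outgoing geodesic depends smoothly on its initial data, so the other end of $\gamma$ has limit angle $o(\tau^3)$.

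On the other hand, $\beta$ passes through the point $r=\tau$, $\phi=\pi/2$, in a direction almost orthogonal to the radius. Hence $\gamma$ has Clairaut constant $c=\tau(1+o(1))$. We conclude that $\Theta(c)=\pi+o(c^3)$, contrary to \eqref{cubic}.
\end{proof}

\section{Degenerate quasi-Fuchsian surfaces}
In this section we prove Theorem \ref{degthm}, and then we deform $\Gamma_*$ so as to make the closed surface unstable.

\subsection{Construction of the surfaces}
Take a hyperbolic sphere with $\mathfrak g+1$ geodesic boundary components, one of which, $c_k$, has length $\ell_k\to0$. Let $X_k$ be its double, which has genus $\mathfrak g$, and let $\iota_k$ be the reflection of $X_k$ fixing the boundary. Choose a point $o_k\in c_k$.

To a geodesic $\alpha\subset\Hyp^2$ we associate the quadratic differential $q_\alpha$ which equals $(d\zeta/\zeta)^2$ when $\alpha$ is the imaginary axis of the upper half-plane. Then $|q_\alpha|=\cosh^{-2}d(\cdot,\alpha)$. Let $q_k=\sum_\alpha q_\alpha$ be the Petersson series over the lifts of $c_k$. By the collar lemma \cite{Bu}, the $W_k$-neighborhoods of these lifts are disjoint, for some $W_k\to\infty$.

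Given $x\in\Hyp^2$, let $\alpha(x)$ be a nearest lift. The neighborhood of any other lift $\alpha$ contains a unit ball on which $d(x,\cdot)\le d(x,\alpha)-W_k+2$. These balls are disjoint, so
\begin{equation}\label{pet}
|q_k-q_{\alpha(x)}|(x)\le Ce^{-2W_k}\int_{\Hyp^2}e^{-2d(x,\cdot)}\le Ce^{-2W_k}.
\end{equation}
Thus $q_k$ is a holomorphic quadratic differential on $X_k$ with $\max|q_k|\to1$. It satisfies $\iota_k^*q_k=\bar q_k$.

Starting from $u=0$ at $t=0$, we continue the solution of \eqref{gauss} for $q=q_k$ by the implicit function theorem, as long as the largest eigenvalue of $L$ is negative. Along this branch $u$ is $\iota_k$-invariant and $\lambda\le C$. The maximum principle gives $1\le e^{-2u}\le1+C^2$, and hence $t\max|q_k|\le C$. So the branch ends at a time $t_k$, bounded uniformly in $k$, with an invariant solution $u_k$ for which the largest eigenvalue of $L=L_k$ is zero. Let $\f_k>0$ be the corresponding eigenfunction, with $\max\f_k=1$.

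The functions $u_k$ and all their derivatives are bounded uniformly in $k$. Let $f_k:\Hyp^2\to\Hyp^3$ be the equivariant minimal immersion with data \eqref{data}. In the next lemma we recenter $f_k$ at a point $x_k$, composing it with isometries of the source and of the target.

\begin{lemma}\label{limits}
After passing to a subsequence in $k$, there is a critical helicoid $H_a$ with the following property. For any points $x_k$, a subsequence of the recentered maps $f_k$ converges in $C^\infty_{loc}$. The limit is a totally geodesic isometric embedding if the distance of $x_k$ from the lifts of $c_k$ tends to infinity, and it is a bi-Lipschitz parametrization of $H_a$ otherwise. In the second case, translations along the lift correspond to screw motions, and the lift corresponds to the axis.
\end{lemma}
\begin{proof}
In the first case $q_k\to0$ locally, by \eqref{pet}. The limit metric is complete, conformal to $g_0$ and of curvature $-1$, so it equals $g_0$.

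In the second case we may assume that $x_k$ is a lift of $o_k$ on the imaginary axis. We pass to a subsequence along which $t_k\to t$ and $u_k$, $\f_k$ converge locally. These functions are invariant under the dilation by $e^{\ell_k}$, so their limits are invariant under all dilations. At a maximum point of $\f_k$ we have $\lambda\ge1$. By \eqref{pet}, such a point stays at bounded distance from $c_k$, and $t>0$. The limit of $\f_k$ is therefore a bounded positive invariant Jacobi field.

In the coordinate $\log\zeta=s+iy$, the limit data are $\mathrm I=e^{2U(y)}(ds^2+dy^2)$ and $\II=2t\,ds\,dy$. The Gauss equation reads $U''=e^{2U}+t^2e^{-2U}$, and $U'(\pi/2)=0$ by the reflection symmetry. After translating $y$ and rescaling $(s,y)$, we have $U(0)=U'(0)=0$, and $t$ is replaced by some $a>0$. By \eqref{helforms}, $\log V$ solves the same Cauchy problem. Both metrics are complete, so the limit is $H_a$. The parametrization is bi-Lipschitz because the $u_k$ are uniformly bounded.
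\end{proof}

\begin{lemma}\label{qf}
For large $k$, the maps $f_k$ are embeddings and are quasi-isometric with uniform constants. Their holonomy groups $\Gamma_k$ are quasi-Fuchsian. If $\Lambda_k$ is the limit set and $E_k\in\A(\Lambda_k)$, then $\partial E_k$ is the normal graph over $\Sigma_k=f_k(\Hyp^2)$ of a function $v_k$ with $\|v_k\|\to0$.
\end{lemma}
\begin{proof}
All the limits in Lemma \ref{limits} are bi-Lipschitz embeddings with a common constant. Hence there is $A$ such that, for every $R$ and all $k\ge k(R)$, the map $f_k$ sends geodesic segments of length $R$ to $(A,A)$-quasi-geodesics. If $R$ is large in terms of $A$, a path in $\Hyp^3$ with this local property is a global quasi-geodesic, with constants depending only on $A$ \cite[Chapter 3]{CDP}. So the $f_k$ are uniformly quasi-isometric.

It follows that the holonomy is faithful and quasi-Fuchsian, and that $f_k$ extends to a homeomorphism of the circle at infinity onto $\Lambda_k$. By the Morse lemma, the convergence in Lemma \ref{limits} is uniform on the closed disk, and the convex hull of $\Lambda_k$ lies within a uniform distance of $\Sigma_k$. Points with close images are at bounded distance, and the limit maps are embeddings. Therefore $f_k$ is an embedding with a tubular neighborhood of uniform size.

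Recenter now at arbitrary points $x_k$. A subsequence of the $E_k$ converges to an element of $\A(\Lambda)$, where $\Lambda$ is a round circle or $\Lambda_a$. By the convex hull property or by Proposition \ref{crit} ii), its boundary is the limit of $\Sigma_k$. The convergence is smooth and of multiplicity one, and every point of $\partial E_k$ is within a uniform distance of $\Sigma_k$. This proves the last claim.
\end{proof}

\subsection{Uniqueness of the minimizer}
Fix a smooth even function $\chi\ge0$, supported in $[-1,1]$, with $\chi(0)>0$, and set $\chi_k=\chi(d(\cdot,c_k))$ on $X_k$. We also write $\chi$ for the limit of $\chi_k$ on $H_a$.

\begin{lemma}\label{inv}
For large $k$, the operators $(v,F)\mapsto(L_kv-F\chi_k,\,v(o_k))$ are isomorphisms from $C^{2,1/2}(X_k)\times\R$ onto $C^{0,1/2}(X_k)\times\R$, with uniformly bounded inverses.
\end{lemma}
\begin{proof}
These operators are Fredholm of index zero. If the claim fails, then along a subsequence there are $(v_k,F_k)$ with $\|v_k\|+|F_k|=1$ whose images tend to zero. Recentering at $o_k$, we obtain in the limit a number $F$ and an invariant function $v$ on $H_a$, bounded in $C^1$, with $Lv=F\chi$ and $v(0)=0$.

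The Wronskian $V(jv'-vj')$ has derivative $FVj\chi$, and it tends to zero at both ends by Proposition \ref{crit} i). Hence $F=0$, and $v$ is a multiple of $j$, so $v=0$. Thus $F_k\to0$, and $v_k\to0$ at bounded distance from $c_k$. Far from $c_k$ the potential of $L_k$ is close to $-2$, so the maximum principle gives $\max|v_k|\to0$. Schauder estimates now yield $\|v_k\|\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{degthm}]
Let $\M_k$ be the mean curvature operator for graphs over $\Sigma_k/\Gamma_k$. On a fixed ball of $C^{2,1/2}$, its derivatives of each order are bounded uniformly in $k$. By Lemma \ref{inv} and the implicit function theorem, the problem
\begin{equation}\label{ls}
\M_k(v)=F\chi_k,\qquad v(o_k)=\tau
\end{equation}
has a unique small solution $(v_k(\tau),F_k(\tau))$ for small $|\tau|$. The neighborhoods involved, and the bounds for the derivatives in $\tau$, are independent of $k$.

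The reflection $\iota_k$ preserves $\mathrm I$ and changes the sign of $\II$. So $(x,z)\mapsto(\iota_kx,-z)$ is an isometry of the ambient metric, and $\M_k(-v\circ\iota_k)=-\M_k(v)\circ\iota_k$. Since $\iota_k$ preserves $o_k$ and $\chi_k$, the function $F_k$ is odd. Moreover $F_k'(0)=0$, because $(\f_k/\f_k(o_k),0)$ solves the linearized problem. Therefore
$$
F_k(\tau)=\kappa_k\tau^3+O(\tau^5),\qquad\|v_k(\tau)\|=O(\tau),
$$
uniformly in $k$.

Suppose that $\kappa_k\to0$ along a subsequence. Recentering at $o_k$ and letting $k\to\infty$ for each fixed $\tau$, we would obtain a family excluded by Proposition \ref{crit} iii). So $|\kappa_k|$ is bounded away from zero for large $k$, and $\tau=0$ is the only zero of $F_k$ in an interval independent of $k$.

By Lemmas \ref{extr} and \ref{qf}, the extremal elements of $\A(\Lambda_k)$ are bounded by graphs of functions $v_k^\pm$ on $X_k$, with $\M_k(v_k^\pm)=0$ and $\|v_k^\pm\|\to0$. These functions solve \eqref{ls} with $F=0$. Hence $v_k^\pm(o_k)=0$ for large $k$, and $v_k^\pm=0$ by uniqueness. We take $\Gamma_*=\Gamma_k$ for one such $k$.
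\end{proof}

\subsection{Loss of stability}
From now on $k$ is fixed. We write $X$, $q$, $u_*$, $t_*$, $f_*$, $L_*$, $\f$ for the corresponding objects, and we identify $\Sigma_*$ with $\Hyp^2$. Let $N=\Hyp^2\times(-\delta_0,\delta_0)$ be a tubular neighborhood of $\Sigma_*$, with $E_*\cap N=\{z<0\}$. For an admissible map $\Phi$, we denote by $\M_\Phi$ the mean curvature operator for graphs in $N$ with respect to the metric $\Phi^*g$.

\begin{proposition}\label{unfold}
For all $\eta,\e>0$ there are a quasi-Fuchsian group $\Gamma_0$, an $\eta$-admissible map $\Phi_0$ conjugating $\Gamma_*$ to $\Gamma_0$, and smooth functions $w^-<w^+$ on $X$, such that $\|w^\pm\|\le\e$ and
$$
\M_{\Phi_0}(w^-)<0<\M_{\Phi_0}(w^+).
$$
\end{proposition}
\begin{proof}
At $(u_*,t_*)$, the linearization of \eqref{gauss} in $u$ is self-adjoint with kernel $\R\f$. The derivative in $t$ is $-2t_*|q|^2e^{-2u_*}$, which is not orthogonal to $\f$. So the nearby solutions form a smooth curve $(u_s,t_s)$, whose tangent at $s=0$ is $(\f,0)$. Along this curve, the derivative at $s=0$ of the potential of the linearization is
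$$
-4\big(e^{2u_*}+t_*^2|q|^2e^{-2u_*}\big)\f<0 .
$$
For small $s<0$ its largest eigenvalue is therefore positive, and the Jacobi operator $L_s$ admits a positive function $\f_s$ on $X$ with $L_s\f_s>0$.

As $s\to0$, the associated immersions $f_s$ converge to $f_*$ in $C^\infty_{loc}$, and their holonomies converge. By Section \ref{almost}, the holonomy of $f_s$ is quasi-Fuchsian and is conjugate to that of $f_*$ by an $\eta$-admissible map $\Phi_s$, with $\Phi_s\to\mathrm{id}$ in $C^\infty_{loc}$. The immersion $\Phi_s^{-1}\circ f_s$ is $\Gamma_*$-equivariant and close to $f_*$. Its image is thus the graph of a function $w_s$ on $X$, with $\M_{\Phi_s}(w_s)=0$ and $\|w_s\|\to0$.

Fix a small $s<0$. Let $\xi>0$ be the vertical variation of this graph whose normal component is $\f_s$. The derivative of $\M_{\Phi_s}$ at $w_s$ in the direction $\xi$ is $L_s\f_s>0$. So $w^\pm=w_s\pm\tau\xi$ have the required properties for small $\tau>0$.
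\end{proof}

\section{Multidimensional families of minimizers}
We now describe all minimizers for the curves $\Phi(\Lambda_*)$, where $\Phi$ is admissible. No invariance of $\Phi$ is assumed. We pull everything back by $\Phi$, so that perimeters refer to $\Phi^*g$. For $|v|<\delta_0$ we set $D_v=(E_*\setminus N)\cup\{(x,z)\in N:z<v(x)\}$.

\subsection{Sub-solutions and super-solutions}
The following barriers are the only place where we use that $\Hyp^2$ has a spectral gap.

\begin{lemma}\label{barrier}
There are $\lambda_0,\vartheta,C_0>0$ such that, for every geodesic $\alpha\subset\Hyp^2$, there is a smooth function $\psi_\alpha>0$ on $\Hyp^2$ satisfying
$$
L_*\psi_\alpha\le-\lambda_0\psi_\alpha,\quad |\nabla\psi_\alpha|+|\nabla^2\psi_\alpha|\le C_0\psi_\alpha,\quad \psi_\alpha\ge1\text{ on }\alpha,\quad\psi_\alpha\le C_0e^{-\vartheta d(\cdot,\alpha)}.
$$
\end{lemma}
\begin{proof}
The functions $\f$ and $e^{2u_*}$ are bounded above and below by positive constants. By the Poincar\'e inequality on $\Hyp^2$, there is $\lambda_0>0$ such that, in the induced metric,
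$$
-\int vL_*v=\int\f^2|\nabla(v/\f)|^2\ge2\lambda_0\int v^2\qquad\text{for all }v\in C_c^\infty(\Hyp^2).
$$
Fix $o\in\Hyp^2$ and a non-zero smooth function $\chi_0\ge0$ with compact support. Let $G\in H^1$ solve $-(L_*+\lambda_0)G=\chi_0$. Testing with the negative part of $G$ and using the strong maximum principle, we get $G>0$.

Next we test with $m^2G$, where $m=\exp(2\vartheta\min\{d(o,\cdot),R\})$ and $\vartheta$ is so small that $|\nabla m|^2\le\lambda_0m^2/2$. This gives $\frac{\lambda_0}2\int m^2G^2\le\int\chi_0m^2G\le C$, uniformly in $R$. Local elliptic estimates then yield $G\le Ce^{-2\vartheta d(o,\cdot)}$. We also have $|\nabla G|+|\nabla^2G|\le CG$. Away from the support of $\chi_0$ this follows from the Harnack and Schauder estimates, and near it from compactness.

Let $\psi_\alpha$ be the sum of the translates $G\circ\gamma^{-1}$ over all $\gamma\in\pi_1(X)$ with $d(\gamma o,\alpha)\le\operatorname{diam}X$. The first two inequalities pass to the sum. On $\alpha$ the sum is bounded below by a positive constant independent of $\alpha$, which we normalize to be $1$. Parametrize $\alpha$ by arc length so that $\alpha(0)$ is the point nearest to a given $x$. Then $d(x,\alpha(n))\ge\max\{d(x,\alpha),|n|\}$. Only a bounded number of the points $\gamma o$ lie near each $\alpha(n)$, so
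$$
\psi_\alpha(x)\le C\sum_{n\in\Z}e^{-2\vartheta d(x,\alpha(n))}\le Ce^{-\vartheta d(x,\alpha)} .\qedhere
$$
\end{proof}

Let $\Phi$ be $\eta$-admissible. At any point where the $2$-jets of $v$ and $v'$ have size at most $\delta_1$, we can write
\begin{equation}\label{lin}
\M_\Phi(v)-\M_\Phi(v')=\mathcal L(v-v'),
\end{equation}
where $\mathcal L$ is the average of the linearizations along the segment from $v'$ to $v$. Its coefficients differ from those of $L_*$ by $O(\delta_1+\eta)$, uniformly on $\Hyp^2$. We fix $\delta_1<\delta_0$ and an upper bound for $\eta$ so small that all these operators are uniformly elliptic and, by Lemma \ref{barrier},
\begin{equation}\label{super}
\mathcal L\psi_\alpha<0\qquad\text{for every }\alpha .
\end{equation}

Suppose that $v,v'$ solve $\M_\Phi=0$ on a bounded open set $U$, with norms at most $\delta_1$. Then $(v-v')/\psi_\alpha$ solves an elliptic equation with negative zero order coefficient. Hence, for $M\ge0$,
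\begin{equation}\label{mp}
v-v'\le M\psi_\alpha\ \text{ on }\partial U\quad\Longrightarrow\quad v-v'\le M\psi_\alpha\ \text{ in }U .
\end{equation}
Moreover, non-negative differences of such solutions satisfy the Harnack inequality with uniform constants.

\begin{proposition}\label{oneside}
There is $\e\in(0,\delta_1)$ such that the following holds for all small $\eta$. Let $\Phi$ be $\eta$-admissible and $\|v\|\le\e$. If $\M_\Phi(v)\le0$, then $D_v$ is outer minimizing. If $\M_\Phi(v)\ge0$, then $D_v$ is inner minimizing.
\end{proposition}
\begin{proof}
We prove the first statement, the second being symmetric. Set $\delta=\delta_1/(3+2C_0)$ and $Z=\{z=\delta\}$.

\smallskip\noindent
{\it Step 1 (Barriers outside the slab).} We claim that, for small $\e<\delta$ and $\eta$, every $p\in Z$ admits a local minimizer $E_p$ for $\Phi^*g$ with $D_\e\subset E_p$ and $p\notin\overline{E_p}$. Otherwise there are counterexamples $\Phi_i$, $p_i$ with $\e_i,\eta_i\to0$. Composing with elements of $\Gamma_*$ on the right and with isometries on the left, we may assume that $p_i\to p\in Z$ and that $\Phi_i\to\mathrm{id}$ uniformly on the closed ball.

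By Theorem \ref{degthm}, the sets $E_j$ of Lemma \ref{extr} for $\Lambda_*$ decrease to $E_*$. Fix $j$ with $p\notin\overline{E_j}$. The surface $\Sigma_*$ is not a component of $\partial E_j$, since $\Lambda_*\subset\Om_j^-$. By the strong maximum principle, $\Sigma_*\subset E_j$. Thus $E_j\cup\Om_j^-$ is a neighborhood, in the closed ball, of the closure of $E_*$. For large $i$ it contains $\Phi_i(D_{\e_i})$, while $\Phi_i(p_i)\notin\overline{E_j}$. So $\Phi_i^{-1}(E_j)$ has the required properties, a contradiction.

\smallskip\noindent
{\it Step 2 (Truncation).} Let $F\supset D_v$ with $F\setminus D_v\Subset B$. Finitely many of the open sets $\Hyp^3\setminus\overline{E_p}$ cover $Z\cap\overline B$. By Lemma \ref{comp}, intersecting $F$ with the corresponding sets $E_p$ does not increase its perimeter in $B$, and it preserves the inclusion $F\supset D_v$. The closure of the new set misses $Z$. Discarding its part beyond $Z$, which is compactly contained in $B$, we may assume that $D_v\subset F\subset D_\delta$.

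\smallskip\noindent
{\it Step 3 (Calibration).} Fix one of the functions $\psi=\psi_\alpha$. The graphs of $v+s\psi$, $s\in\R$, foliate the slab $\{|z|\le\delta\}$. At points of the slab we have $|s\psi|\le2\delta$, so the $2$-jet of $v+s\psi$ has size at most $\delta_1$. Let $Y$ be the upward unit normal field of this foliation. By \eqref{lin} and \eqref{super},
$$
\operatorname{div}Y=-\M_\Phi(v+s\psi)=-\M_\Phi(v)-s\,\mathcal L\psi\ge0\qquad\text{for }s\ge0 .
$$
Since $Y$ is the outer normal of $D_v$ on its boundary, the divergence theorem gives
$$
0\le\int_{F\setminus D_v}\operatorname{div}Y\le P(F;B)-P(D_v;B).\qedhere
$$
\end{proof}

We fix this value of $\e$, and we set $\Sol_\Phi=\{v:\ \|v\|\le\e,\ \M_\Phi(v)=0\}$. This set is compact for locally uniform convergence.

\begin{proposition}\label{ident}
There is a function $e(\eta)$, tending to zero with $\eta$, such that the following holds for small $\eta$ and every $\eta$-admissible $\Phi$.
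\begin{itemize}
\item[i)] The map $v\mapsto\Phi(D_v)$ is a homeomorphism of $\Sol_\Phi$ onto $\A(\Phi(\Lambda_*))$, and $\|v\|\le e(\eta)$ for all $v\in\Sol_\Phi$.
\item[ii)] Let $v^-\le v^+$ correspond to the extremal minimizers, and let $\|w\|\le\e$. If $\M_\Phi(w)\ge0$, then $w\le v^+$. If $\M_\Phi(w)\le0$, then $w\ge v^-$.
\end{itemize}
\end{proposition}
\begin{proof}
By Proposition \ref{oneside}, $\Phi(D_v)$ is a local minimizer for every $v\in\Sol_\Phi$, and it has the right behavior at infinity.

Conversely, let $\Phi_i$ be $\eta_i$-admissible with $\eta_i\to0$, and let $E_i\in\A(\Phi_i(\Lambda_*))$. By the convex hull property and the Morse lemma, $\Phi_i^{-1}(\partial E_i)$ lies within a uniform distance of $\Sigma_*$. Given any points of $\Sigma_*$, we bring them into a compact set by elements of $\Gamma_*$, and we normalize $\Phi_i$ so that $\Phi_i\to\mathrm{id}$. Then $E_i$ converges to the only element $E_*$ of $\A(\Lambda_*)$, with smooth multiplicity one convergence of the boundaries. Hence $E_i=\Phi_i(D_{v_i})$ with $\|v_i\|\to0$. So the map in i) is a continuous bijection defined on a compact space, and i) follows.

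If $\M_\Phi(w)\ge0$, then $\Phi(D_w)$ is inner minimizing. Let $E_j$ be the sets of Lemma \ref{extr} for $\Phi(\Lambda_*)$. Each difference $\Phi(D_w)\setminus E_j$ is bounded, so $\Phi(D_w)\subset E_j$ by Lemma \ref{comp}. Letting $j\to\infty$ we get $w\le v^+$. The other case is symmetric.
\end{proof}

\subsection{Construction of solutions}
Let $B_R\subset\Hyp^2$ be the ball of radius $R\ge1$ centered at $o$. We call a function $b$ on $\partial B_R$ \emph{allowed} if $v^-\le b\le v^+$ and $\|b\|\le\sqrt{e(\eta)}$. The allowed functions form a convex set. For small $\eta$, this set contains the restrictions of all elements of $\Sol_\Phi$.

\begin{lemma}\label{dir}
If $\eta$ is small, independently of $R$, then for every allowed $b$ there is a unique solution $v^R_b$ of $\M_\Phi(v)=0$ on $B_R$ with boundary values $b$ and $\|v_b^R\|\le\e$. It depends continuously and monotonically on $b$, and $v^-\le v_b^R\le v^+$.
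\end{lemma}
\begin{proof}
Uniqueness, monotonicity and the bounds $v^-\le v\le v^+$ follow from \eqref{mp} with $M=0$. If $v$ is such a solution, then $v-v^-$ solves a linear equation as in \eqref{lin}, whose coefficients are uniformly bounded in $C^{0,1/2}$. The circles $\partial B_R$ have uniformly bounded geometry. So the local Schauder estimates up to the boundary give
$$
\|v-v^-\|\le C\big(\sup|v-v^-|+\|b-v^-\|\big)\le C\sqrt{e(\eta)},
$$
with $C$ independent of $R$. For small $\eta$ this improves $\|v\|\le\e$ to $\|v\|\le\e/2$. By \eqref{super}, the linearized Dirichlet problem is uniquely solvable. Existence now follows by the continuity method along the segment from $v^-|_{\partial B_R}$ to $b$, and continuous dependence follows from the implicit function theorem.
\end{proof}

We fix $\eta$ so small that all the preceding statements hold. Any sequence of solutions $v_b^R$ with $R\to\infty$ has a subsequence converging in $C^2_{loc}$ to an element of $\Sol_\Phi$.

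\begin{proposition}\label{fol}
Let $v_0\le v_1$ be distinct elements of $\Sol_\Phi$. Then they are joined by a continuous path $(v_t)_{t\in[0,1]}$ in $\Sol_\Phi$ such that $t\mapsto v_t(x)$ is strictly increasing for every $x$.
\end{proposition}
\begin{proof}
By the Harnack inequality, $v_0<v_1$. On $B_R$, the solutions with boundary values $(1-s)v_0+sv_1$ form a continuous, strictly increasing path from $v_0$ to $v_1$. We reparametrize it as $(v^R_t)$, so that $v_t^R(o)$ is affine in $t$. On each compact set and for large $R$, the Harnack inequality gives
$$
C^{-1}(t-t')\le v_t^R-v_{t'}^R\le C(t-t')\qquad\text{for }t'<t,
$$
with $C$ independent of $R$. A subsequence therefore converges locally uniformly in $(x,t)$, and the limit satisfies the same inequalities.
\end{proof}

\subsection{Asymptotic behavior and dimension of the space of solutions}
We identify the circle at infinity of $\Hyp^2$ with the circle of directions at $o$. Given a smooth function $\beta$ on this circle with values in $[0,1]$, we regard it as a function on $\partial B_R$. Its derivatives with respect to arc length tend to zero as $R\to\infty$. Hence, decreasing $\eta$ once more, we may assume that
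$$
b=(1-\beta)v^-+\beta v^+
$$
is allowed for all $R$ larger than a number depending only on the $C^3$ norm of $\beta$. We denote the corresponding solution by $v^R[\beta]$.

Let $J$ be a closed arc of angle less than $\pi$, and let $H_J$ be the half-plane over $J$, bounded by a geodesic $\alpha_J$. The directions from $o$ to points of $H_J$ lie in $J$. We apply \eqref{mp} on $H_J\cap B_R$, with $M=\sup(v^+-v^-)$ and $\psi_{\alpha_J}$, and we obtain
\begin{equation}\label{decay}
\begin{aligned}
0\le v^+-v^R[\beta]&\le C_0Me^{-\vartheta d(\cdot,\alpha_J)}&&\text{in }H_J\cap B_R,\quad\text{if }\beta=1\text{ on }J,\\
0\le v^R[\beta]-v^-&\le C_0Me^{-\vartheta d(\cdot,\alpha_J)}&&\text{in }H_J\cap B_R,\quad\text{if }\beta=0\text{ on }J.
\end{aligned}
\end{equation}

\begin{proposition}\label{dim}
If $m:=\inf(v^+-v^-)>0$, then $\Sol_\Phi$ has infinite covering dimension.
\end{proposition}
\begin{proof}
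Fix $n\ge1$ and disjoint closed arcs $J_1,\dots,J_n$ of angle less than $\pi$. Choose smooth functions $\beta_i$ with values in $[0,1]$ and disjoint supports, such that $\beta_i=1$ on $J_i$. Choose $x_i\in H_{J_i}$ so far from $\alpha_{J_i}$ that the right-hand side of \eqref{decay} is at most $m/3$ at $x_i$. In the space $C(\Hyp^2)$, with locally uniform convergence, consider the pairs of disjoint closed sets
$$
A_i^-=\{v:\ v(x_i)\le v^-(x_i)+m/3\},\qquad A_i^+=\{v:\ v(x_i)\ge v^+(x_i)-m/3\}.
$$

For large $R$ and $t\in[0,1]^n$, let $Q_R(t)$ be the function $v^R[\sum t_i\beta_i]$, extended to be constant along rays outside $B_R$. The map $Q_R:[0,1]^n\to C(\Hyp^2)$ is continuous. By \eqref{decay}, it sends the face $\{t_i=0\}$ into $A_i^-$ and the face $\{t_i=1\}$ into $A_i^+$.

Suppose that $\dim\Sol_\Phi<n$. By the Eilenberg--Otto theorem \cite[Theorem 1.7.9]{En}, any $n$ pairs of disjoint closed subsets of $\Sol_\Phi$ can be separated by closed sets with empty intersection. So there are continuous functions $g_1,\dots,g_n$ on $\Sol_\Phi$, without common zeros, such that $g_i=\pm1$ on $A_i^\pm\cap\Sol_\Phi$. By Tietze's theorem they extend continuously to $C(\Hyp^2)$, with $g_i=\pm1$ on $A_i^\pm$.

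The Poincar\'e--Miranda theorem gives a point $t_R$ with $g_i(Q_R(t_R))=0$ for all $i$. As $R\to\infty$, a subsequence of $Q_R(t_R)$ converges to an element of $\Sol_\Phi$. This element is a common zero of the $g_i$, a contradiction.
\end{proof}

We can now complete the proofs of the results stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{mainthm}]
We apply Proposition \ref{unfold} with $\eta/2$ and $\e$, obtaining $\Gamma_0$, $\Phi_0$ and $w^\pm$. The limit set of $\Gamma_0$ is $\Lambda_0=\Phi_0(\Lambda_*)$. Given a $K$-quasiconformal map $\omega$, we set $\Phi=\Phi_\omega\circ\Phi_0$, so that $\Phi(\Lambda_*)=\Lambda$.

As $K\to1$, the metric $\Phi^*g$ tends to $\Phi_0^*g$ with three derivatives, uniformly on $\Hyp^3$ and uniformly in $\omega$. The strict inequalities in Proposition \ref{unfold} hold with a uniform margin, since $X$ is compact. Hence, for $K$ close to $1$, the map $\Phi$ is $\eta$-admissible and $\M_\Phi(w^-)<0<\M_\Phi(w^+)$. Proposition \ref{ident} ii) gives
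$$
v^-\le w^-<w^+\le v^+ ,
$$
so that $\inf(v^+-v^-)\ge\min_X(w^+-w^-)>0$.

Claim i) follows from this inequality and Proposition \ref{ident} i). Given $v\in\Sol_\Phi$, Proposition \ref{fol} joins $v^-$ to $v$ and $v$ to $v^+$ by strictly increasing paths, one of which is omitted if $v=v^\pm$. The graphs along these paths foliate the closed region between the graphs of $v^-$ and $v^+$. This proves ii) and path connectedness. The rest of iii) follows from Propositions \ref{ident} and \ref{dim}.

Finally, by quasiconformal stability, all quasi-Fuchsian groups close to $\Gamma_0$ have limit sets of the form $\omega(\Lambda_0)$ with $\omega$ a $K$-quasiconformal map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{phasethm}]
The map $\Phi\circ f_*$ identifies $\Lambda$ with the circle at infinity of $\Hyp^2$. Exhaust $I^\pm$ by increasing compact sets $I_i^\pm$, whose interiors cover $I^\pm$. Choose smooth functions $\beta_i$ with values in $[0,1]$, equal to $1$ on $I_i^+$ and to $0$ on $I_i^-$. Choose radii $R_i\to\infty$ so large that $v^{R_i}[\beta_i]$ is defined. A subsequence of these solutions converges to some $v\in\Sol_\Phi$.

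Let $\xi\in I^\pm$, and let $J\subset I^\pm$ be a short closed arc containing $\xi$ in its interior. By \eqref{decay}, we have $|v-v^\pm|\le C_0Me^{-\vartheta d(\cdot,\alpha_J)}$ on $H_J$. Hence $v(x)-v^\pm(x)\to0$ as $x\to\xi$. The graph of $v$ is at bounded distance from $\Sigma_*$, so $\Phi(x,v(x))$ tends to $\xi$ exactly when $x$ does. Since $\Phi$ is Lipschitz, the set $E=\Phi(D_v)$ has the required behavior.
\end{proof}

\end{document}
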